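\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem{rmq}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lp}{\lessapprox}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inn}{\mathrm{in}}

\title{Global well-posedness and scattering for the Euler-Korteweg system in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
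\maketitle

\begin{abstract}
We consider the Euler-Korteweg system with general pressure and capillarity, near a constant state with positive sound speed. Audiard and Haspot proved that small localized irrotational data give global solutions in dimension $d\geq 3$. We prove global well-posedness and scattering in dimension $2$, where the linear decay is not integrable and traveling waves of arbitrarily small energy exist. The data are small in a Sobolev space built on derivatives and rotations, and in $L^2(|x|^2dx)$. A special case is small data scattering for the two dimensional Gross-Pitaevskii equation. The proof combines an energy estimate in which the rotation field is damped in time with an identity that splits every quadratic interaction into a time non resonant part and a null form.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
On d\'emontre l'existence globale et la diffusion pour le syst\`eme d'Euler-Korteweg en dimension $2$, pour des donn\'ees irrotationnelles petites, localis\'ees et r\'eguli\`eres dans la variable angulaire. La pression et la capillarit\'e sont quelconques, pourvu que la vitesse du son soit strictement positive.
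\end{abstract}

\tableofcontents

\section{Introduction}
The motion of an inviscid capillary fluid with density $\rho$ and velocity $u$ is described by the Euler-Korteweg system
\begin{equation}\label{EK}
\left\{
\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\\
\p_tu+u\cdot\n u+\n g(\rho)=\n\Big(K(\rho)\Delta\rho+\frac12K'(\rho)|\n\rho|^2\Big),\\
(\rho,u)|_{t=0}=(\rho_0,u_0),
\end{array}\right.\qquad x\in\R^d.
\end{equation}
The function $g$ is the chemical potential and $K>0$ is the capillarity. For irrotational flows \eqref{EK} is a quasi-linear Schr\"odinger equation. For $K=1/\rho$ and $g=2(\rho-1)$, the Madelung transform $\psi=\sqrt\rho\,e^{i\phi/2}$, $u=\n\phi$, turns it into the Gross-Pitaevskii equation (see \cite{CDS})
\begin{equation}\label{GP}
i\p_t\psi+\Delta\psi=(|\psi|^2-1)\psi.
\end{equation}
We study solutions close to a constant state $(\rho_c,0)$. The local theory is due to Benzoni-Gavage, Danchin and Descombes.

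\begin{theo}[\cite{BDD}]\label{local}
Let $K>0$ and $g$ be smooth on an open interval $J\subset\R^{+*}$ containing $\rho_c$, and let $s>1+d/2$. If $(\rho_0-\rho_c,u_0)\in H^{s+1}\times H^s$ and $\rho_0$ takes its values in a compact subset of $J$, then \eqref{EK} has a unique local solution with $(\rho-\rho_c,u)\in C([0,T),H^{s+1}\times H^s)$.
\end{theo}

\subparagraph{Blow-up criterion:} the solution extends beyond a finite time $T$ if $\rho$ stays in a compact subset of $J$ and $\int_0^T(\|\Delta\rho\|_{L^\infty}+\|\n u\|_{L^\infty})dt<\infty$. Irrotational data give irrotational solutions.

\paragraph{Scattering in dimension at least three}
Gustafson, Nakanishi and Tsai proved small data scattering for \eqref{GP} when $d\geq4$ \cite{GNT1}, and when $d=3$ for localized data \cite{GNT3}. Guo, Hani and Nakanishi \cite{GHN} replaced localization by angular regularity for $d=3$. For general $K$ and $g$ with $g'(\rho_c)>0$, Audiard and Haspot \cite{AH} obtained global well-posedness and scattering for small localized irrotational data in every dimension $d\geq3$. Audiard \cite{A2} then estimated the lifespan in the presence of vorticity. The arguments of \cite{AH,A2} propagate a time integrable decay rate in $W^{k,p}$, with $p>2d/(d-2)$.

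\paragraph{The case of dimension two}
For $d=2$ there is no such exponent. Linear solutions decay at best like $1/t$, while the nonlinearity is quadratic and loses derivatives. Moreover long waves are governed by the KP-I equation, and under a generic condition on $g$ there are traveling waves of arbitrarily small energy (Audiard \cite{A1}, see also Chiron \cite{Chiron}). Small energy therefore does not imply scattering.

For \eqref{GP}, global existence in the energy space is known \cite{Gerard}, and dispersive solutions were built from prescribed asymptotic data in \cite{GNT2}. For the Cauchy problem \eqref{EK}, the results we know of are lower bounds on the lifespan. We refer to \cite{BDS} for quantum fluids, and to Kurabe, Takada and Yoshizawa \cite{KTY}, whose bound for irrotational data of size $\ve$ in a Sobolev space is $\ve^{-\kappa}$ for any $\kappa<2$. We prove here that small localized data give global solutions, which scatter. To our knowledge the scattering statement is new even for \eqref{GP}.

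\paragraph{Normal forms, space-time resonances}
After normalization the dispersion relation is $H(\xi)=|\xi|\sqrt{1+|\xi|^2}$. Two waves of frequencies $\zeta,\eta$ interact with the phase $\Phi=H(\xi)\pm H(\zeta)\pm H(\eta)$, where $\xi=\zeta+\eta$. This phase vanishes on a hypersurface, so a normal form in the sense of Shatah \cite{Shatah} cannot remove the quadratic terms. Our starting point is the identity
\begin{equation}\label{magic}
\prod_{\pm,\pm}\big(H(\xi)\pm H(\zeta)\pm H(\eta)\big)
=4(3+2e)|\xi|^2|\zeta|^2|\eta|^2-4(1+e)^2(\zeta\wedge\eta)^2,
\end{equation}
where $e=|\xi|^2+|\zeta|^2+|\eta|^2$. It gives an explicit decomposition $1=\Phi\,\mathfrak a+(\zeta\wedge\eta)\,\mathfrak b$. The first term allows an integration by parts in time. The second one is a null form in the sense of Klainerman \cite{Kl}: it gains a factor $1/|x|$ at the cost of one rotation. Since all group velocities are at least $1$, this is essentially a factor $1/t$.

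The general framework is that of space-time resonances \cite{GMS,GNT3}. Decompositions of symbols along the phase were used by Pusateri and Shatah \cite{PS}. The rotation field plays a central part in the works on water waves \cite{GMScap,DIPP,Wang}, and the estimate of the profile on dyadic time intervals follows Ionescu and Pausader \cite{IP}. For KP-I itself, small localized data are treated in \cite{HIT} by another method.

\paragraph{Mixing energy estimates and dispersive estimates}
At low frequencies we allow a small singularity in the profile. The derivatives of the solution still decay like $1/t$ on average, but the solution itself is only shown to decay like $t^{-1+\gamma}$. This loss would ruin an energy estimate involving the rotation field $\Omega$. We use $t^{-\gamma}\Omega$ instead, so that each rotation costs a factor $t^\gamma$. The quadratic estimates gain $t^{-3\gamma}$ and lose at most $t^{2\gamma}$, which closes the argument.

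\paragraph{Plan of the article}
Section \ref{results} contains the statements and notations. The energy estimates are proved in section \ref{secenergy}. In section \ref{secdecay} we set up the bootstrap argument and derive the decay and the localization of the solution. Section \ref{secquad} bounds the nonlinear terms and ends the proof. The multiplier estimates are proved in the appendix.

\section{Main results, tools and notations}\label{results}
\paragraph{The results}
From now on $d=2$.

\begin{assumption}\label{stab}
The functions $K$ and $g$ are smooth near $\rho_c>0$, with $K(\rho_c)>0$ and $g'(\rho_c)>0$.
\end{assumption}

We set $V=(\rho-\rho_c,\n\rho,u)$, $\Omega=x_1\p_2-x_2\p_1$, and
\[
\|V\|_{\mathcal H^{2m}}=\sum_{2j+|\alpha|\leq2m}\|\Omega^j\p^\alpha V\|_{L^2}.
\]

\begin{theo}\label{main}
There exist an integer $m$ and constants $\ve_0,c,C>0$ with the following property. If $u_0$ is irrotational and
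\begin{equation}\label{data}
\ve:=\|V_0\|_{\mathcal H^{2m}}+\|xV_0\|_{L^2}\leq\ve_0,
\end{equation}
then the solution of \eqref{EK} is global and $\|\rho-\rho_c\|_{L^\infty(\R^+\times\R^2)}\leq\rho_c/2$. For $t\geq0$ and $T\geq1$ it satisfies
\[
\|V(t)\|_{H^{2m}}\leq C\ve(1+t)^{C\ve},\qquad \|V(t)\|_{L^4}\leq\frac{C\ve}{(1+t)^{1/2}},
\]
\[
\bigg(\frac1T\int_T^{2T}\|\n V(t)\|_{W^{1,\infty}}^2dt\bigg)^{1/2}\leq\frac{C\ve}{T}.
\]
Moreover it scatters: there is a solution $V_+$ of the system linearized at $(\rho_c,0)$ such that $\|V(t)-V_+(t)\|_{H^{2m-1}}\leq C\ve(1+t)^{-c}$.
\end{theo}

\begin{coro}\label{coroGP}
Let $\psi_0=\sqrt{\rho_0}\,e^{i\phi_0/2}$, where $(\rho_0,\n\phi_0)$ satisfies \eqref{data} with $\rho_c=1$. Then the solution of \eqref{GP} on $\R^2$ never vanishes. It has the form $\sqrt\rho\,e^{i\phi/2}$, and $(\rho,\n\phi)$ decays and scatters as in theorem \ref{main}.
\end{coro}

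\begin{rmq}
Together with \cite{AH}, this gives global well-posedness for small, smooth, localized irrotational data in every dimension $d\geq2$. The two decay rates are those of the linear flow. Condition \eqref{data} holds if $\|\la x\ra^mV_0\|_{H^{2m}}$ is small. For radial data it reduces to the smallness of $V_0$ in $H^{2m}$ and of $xV_0$ in $L^2$.
\end{rmq}

\begin{rmq}
The weight $|x|$ is the one used in \cite{AH} for $d=3,4$, and we need no assumption in $L^{p}$, $p<2$. On the other hand we assume angular regularity, and we do not know whether it can be dropped without increasing the weight. The integer $m$ is very large and we have not tried to reduce it.
\end{rmq}

\paragraph{Some tools and notations}
After rescaling $t,x,\rho$ and adding a constant to $g$, we have $\rho_c=K(1)=g'(1)=1$ and $g(1)=0$. We write $n=\rho-1$. It is convenient to prescribe the data at time $t=1$.

\subparagraph{Parameters}
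We fix
\[
\beta=\tfrac1{40},\qquad\gamma=\tfrac\beta3,\qquad\sigma=\tfrac12+\delta,\qquad m\geq10^3/\delta,
\]
where $\delta>0$ is a small absolute constant chosen in section \ref{secend}. Constants in $\lesssim$ may depend on $K,g,\delta,m$. Given a time scale $T\geq1$, we write $A\lp B$ for $A\lesssim T^{C\delta}B$, where $C$ is an absolute constant, independent of $\delta$ and $m$. The letters $T,\lambda,\lambda_i$ denote dyadic numbers, $P_\lambda$ is the radial Littlewood-Paley projector on $|\xi|\sim\lambda$, and $h_\lambda=P_\lambda h$.

\subparagraph{Functional spaces}
Let $O_\theta$ be the rotation of angle $\theta\in\T$. For a scalar function $h$ and a vector field $v$ we define the lifts
\[
h^\sharp(x,\theta)=h(O_\theta x),\qquad v^\sharp(x,\theta)=O_\theta^{-1}v(O_\theta x).
\]
For each $\theta$, the lift of a solution of \eqref{EK} is a solution. We have $\p_\theta h^\sharp=\Omega h^\sharp=(\Omega h)^\sharp$, and the norm of $\mathcal H^{2m}$ is equivalent to $\sum_{2j+|\alpha|\leq 2m}\|\p_\theta^j\p_x^\alpha V^\sharp\|_{L^2(\R^2\times\T)}$.

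The space $\A=H^2(\T)$ is a Hilbert space and an algebra, and it embeds in $C^1(\T)$. We set
\[
|h|_\A(x)=\|h^\sharp(x,\cdot)\|_\A,\qquad\|h\|_p=\big\||h|_\A\big\|_{L^p(\R^2)}.
\]
\emph{The notation $\|\cdot\|_p$ always refers to this norm}, and the usual norm is written $\|\cdot\|_{L^p}$. The function $|h|_\A$ is radial, and
\[
|h|+|\Omega h|\lesssim|h|_\A,\qquad|h_1h_2|_\A\lesssim|h_1|_\A|h_2|_\A,\qquad\|h\|_2\sim\|\la\Omega\ra^2h\|_{L^2}.
\]
Operators that commute with rotations commute with the lift. Estimates that rely on kernel bounds or on Plancherel's formula are applied to $h^\sharp$, seen as an $\A$-valued function of $x$. H\"older's inequality in the radius and the angular Fourier variable gives
\begin{equation}\label{interp}
\big\||x|^s\la\Omega\ra^jh\big\|_{L^2}\leq\|xh\|_{L^2}^s\,\|\la\Omega\ra^{j/(1-s)}h\|_{L^2}^{1-s},\qquad0<s<1.
\end{equation}

\subparagraph{Dispersion for the group $e^{-itH}$}
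Let $H=|D|\la D\ra$. We also write $H(r)=r\la r\ra$, so that $H'\geq1$ and $H''(r)\sim r/\la r\ra$. We use the two dimensional dispersive estimate of \cite{GNT1,GNT2}:
\begin{equation}\label{disp}
\|e^{-itH}P_\lambda\|_{L^1\to L^\infty}\lesssim|t|^{-1}\quad\text{uniformly in }\lambda.
\end{equation}
We also use the local smoothing estimate
\begin{equation}\label{smoothing}
\int_\R\|e^{-itH}h\|_{L^2(|x|\leq R)}^2dt\lesssim R\|h\|_{L^2}^2.
\end{equation}
It follows from Plancherel's formula in $t$, the bound $H'\geq1$, and the inequality $\int_{|x|\leq R}|\int_{\mathbb S^1}e^{irx\cdot\omega}a(\omega)d\omega|^2dx\lesssim(R/r)\|a\|_{L^2}^2$ (\cite{Hor}, theorem 7.1.26).

\section{Reformulation of the equations and energy estimates}\label{secenergy}
Until section \ref{secend} we consider an irrotational solution on $[1,T_*]$ such that $V$ is in the Schwartz class and $\|V\|_{W^{1,\infty}}$ is small. We write $u=\n\phi$ and
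\[
z=\la D\ra n+i|D|\phi,\qquad\text{so that}\qquad n=\la D\ra^{-1}\operatorname{Re}z,\quad u=\n|D|^{-1}\operatorname{Im}z.
\]
Thus $z$ and $V$ are obtained from each other by multipliers of order $0$. The system reads
\begin{equation}\label{eqz}
\p_tz+iHz=\N:=-\la D\ra\dv(nu)-i|D|\mathcal P,
\end{equation}
\[
\mathcal P=\tfrac12|u|^2+\big(g(1+n)-n\big)-\big(K(1+n)-1\big)\Delta n-\tfrac12K'(1+n)|\n n|^2.
\]
In these variables the nonlinearity vanishes at $\xi=0$, so no preliminary normal form is needed.

For the energy estimate we use the variables of \cite{BDD,AH}. Let $l=\int_1^\rho\sqrt{K(r)/r}\,dr$. We see $a=\sqrt{\rho K(\rho)}$ and $\widetilde g=g(\rho)$ as functions of $l$, so that $a(0)=\widetilde g'(0)=1$. Then $\Psi=\phi+il$ solves
\begin{equation}\label{eqPsi}
\p_t\Psi+ia\Delta\Psi+\tfrac12\n\Psi\cdot\n\Psi+\widetilde g(l)=0.
\end{equation}

Let $\omega=t^{-\gamma}$. For $I=(j,\alpha)$ we set $D^I=(\omega\p_\theta)^j\p_x^\alpha$ and $|I|=2j+|\alpha|$. For functions on $\R^2\times\T$, let $\|F\|_{(s)}$ be the Sobolev norm with Fourier weight $(1+|\xi|^2+\omega|k|)^{s/2}$, $k\in\mathbb Z$. For even $s$ it is equivalent to $\sum_{|I|\leq s}\|D^IF\|_{L^2}$, uniformly in $\omega$. Finally we set $\Theta(F)=\|\n_xF\|_{L^\infty}+\|\n_x^2F\|_{L^\infty}+\|\omega\p_\theta F\|_{L^\infty}$.

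\begin{prop}\label{energy}
For $1\leq t\leq T_*$,
\[
\|V^\sharp(t)\|_{(2m)}\lesssim\|V^\sharp(1)\|_{(2m)}\exp\bigg(C\int_1^t\big(\|\n V\|_{W^{1,\infty}}+s^{-\gamma}\|V\|_\infty\big)ds\bigg).
\]
\end{prop}

\begin{proof}
\textbf{Product rules.} We first recall the anisotropic Gagliardo-Nirenberg inequality, uniform in $\omega$:
\begin{equation}\label{GN}
\|D^IF\|_{L^{2s/|I|}}\lesssim\|F\|_{L^\infty}^{1-|I|/s}\|F\|_{(s)}^{|I|/s},\qquad0\leq|I|\leq s.
\end{equation}
The endpoint cases are clear. Otherwise let $F=\sum_{\nu\geq0}F_\nu$ be a dyadic decomposition adapted to the Fourier weight. The function $F^*=(\sum_\nu4^{\nu(s-|I|)}|D^IF_\nu|^2)^{1/2}$ satisfies $\|F^*\|_{L^2}\lesssim\|F\|_{(s)}$, and $|D^IF_\nu|\lesssim2^{\nu|I|}\min(\|F\|_{L^\infty},2^{-\nu s}F^*)$. Summing in $\nu$ gives $|D^IF|\lesssim\|F\|_{L^\infty}^{1-|I|/s}(F^*)^{|I|/s}$, hence \eqref{GN}.

As usual, \eqref{GN} implies the composition rule in the norm $\|\cdot\|_{(2m)}$, and the bound $\|D^IF\,D^JG\|_{L^2}\lesssim\|F\|_{L^\infty}\|G\|_{(s)}+\|G\|_{L^\infty}\|F\|_{(s)}$ for $|I|+|J|\leq s$. We deduce that if $1\leq|I|,|J|\leq2m$ and $|I|+|J|\leq2m+2$, then
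\begin{equation}\label{product}
\|D^IF\,D^JG\|_{L^2}\lesssim\Theta(F)\|G\|_{(2m)}+\Theta(G)\|F\|_{(2m)}.
\end{equation}
Indeed this is obvious if $|I|=1$ or $|J|=1$. Otherwise each of $D^I,D^J$ contains a factor $\omega\p_\theta$ or $\p_x^2$. We move these factors on $F$ and $G$, and apply the previous bound with $s=2m-2$.

\smallskip\noindent\textbf{The differentiated equation.} We work with the lifts and omit the sign $\sharp$. The vector $W=(l,\n\Psi)$ is a smooth function of $V$ and conversely. Hence $\|W\|_{(2m)}\sim\|V\|_{(2m)}$, and $\Theta(W)$ is bounded by a multiple of the integrand in the statement. Let $D=(\omega\p_\theta)^j\Delta^k$ with $1\leq j+k\leq m$, and $v=v_1+iv_2=D\Psi$. From \eqref{eqPsi},
\[
\p_tv+ia\Delta v+2ik\n a\cdot\n v+\n\Psi\cdot\n v+\widetilde g'v_2=-\frac{j\gamma}tv+\mathcal R.
\]
Here $\mathcal R$ is a linear combination of terms, all with $|I|+|J|\leq2m$, of the form
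\[
D^Ia\,D^J\Delta\Psi\quad(|I|\geq2),\qquad D^I\n\Psi\cdot D^J\n\Psi,\quad D^I(\widetilde g'(l))\,D^Jl\quad(|I|,|J|\geq1).
\]
Since $\Delta\Psi$ is a first derivative of $W$, \eqref{product} applies to all the terms of $\mathcal R$ and $\n\mathcal R$, except $D^I\n a\,\Delta\Psi$ with $|I|=2m$. For this term we use that $\n a$ is itself a smooth function of $W$. We obtain $\|\mathcal R\|_{L^2}+\|\n\mathcal R\|_{L^2}\lesssim\Theta(W)\|W\|_{(2m)}$.

\smallskip\noindent\textbf{The gauge.} Following \cite{BDD,AH}, let $\varphi=\rho a^{2k}$ and $\mathcal A=(a/\varphi)\dv(\varphi\n\,\cdot)$. Since $d\rho/dl=\rho/a$, we have $\mathcal A=a\Delta+(\n l+2k\n a)\cdot\n$. The equation becomes
\[
(\p_t+u\cdot\n)v_1-\mathcal Av_2+\widetilde g'v_2=-\tfrac{j\gamma}tv_1+\operatorname{Re}\mathcal R,\qquad
(\p_t+u\cdot\n)v_2+\mathcal Av_1=-\tfrac{j\gamma}tv_2+\operatorname{Im}\mathcal R.
\]
We differentiate in time
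\[
\mathcal E_D=\int_{\R^2\times\T}\varphi\Big(|\n v_1|^2+|\n v_2|^2+\frac{\widetilde g'}av_2^2\Big).
\]
After an integration by parts, the terms containing $\mathcal A$ and the term $\widetilde g'v_2$ contribute
\[
2\int\frac\varphi a\Big(-\mathcal Av_1\,(\mathcal Av_2-\widetilde g'v_2)+\mathcal Av_2\,\mathcal Av_1-\widetilde g'v_2\,\mathcal Av_1\Big)=0.
\]
The terms $-j\gamma v/t$ give a nonpositive contribution. Since $(\p_t+u\cdot\n)l=-a\dv u$, the transport terms and the derivatives of the coefficients contribute $O(\|\n u\|_{L^\infty}\mathcal E_D)$. Therefore $\frac d{dt}\mathcal E_D\lesssim\Theta(W)\|W\|_{(2m)}^2$.

The physical energy $\int\mathfrak e\,dx$, with $\mathfrak e=\frac12\rho|u|^2+\frac12K|\n\rho|^2+\int_1^\rho g\sim|V|^2$, is conserved. Adding it to $\sum_D\mathcal E_D$ gives a quantity equivalent to $\|W\|_{(2m)}^2$, and Gronwall's lemma concludes.
\end{proof}

The next estimate expresses an approximate finite speed of propagation.

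\begin{prop}\label{flux}
Let $k\geq1$ be an integer, and let $\vartheta\geq1$ be a function on $\R^2$ with $|\n\vartheta|\leq\kappa\leq1$. Then
\[
\|\vartheta^kV(t)\|_{L^2}^{1/k}\lesssim\|\vartheta^kV(1)\|_{L^2}^{1/k}+\kappa\int_1^t\|V(s)\|_{H^k}^{1/k}ds.
\]
\end{prop}

\begin{proof}
By truncation we may assume that $\vartheta$ is bounded. The local conservation of energy reads
\[
\p_t\mathfrak e+\dv\Big(\rho u\big(\tfrac12|u|^2+g-K\Delta\rho-\tfrac12K'|\n\rho|^2\big)-K\p_t\rho\,\n\rho\Big)=0,
\]
and the flux is $O(|V|(|V|+|\n V|))$. On a unit square $Q$, $\vartheta$ is comparable to a constant and $\|V\|_{H^1(Q)}\lesssim\|V\|_{L^2(Q)}^{1-1/k}\|V\|_{H^k(Q)}^{1/k}$. We sum over the squares with H\"older's inequality. The quantity $y=(\int\vartheta^{2k}\mathfrak e)^{1/2}$ then satisfies $(y^2)'\lesssim\kappa y^{2-1/k}\|V\|_{H^k}^{1/k}$, which gives the result.
\end{proof}

\section{Decay and localization of the solution}\label{secdecay}
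Let $f=e^{itH}z$ be the profile and $I_T=[T,2T]\cap[1,T_*]$. We use the norms
\[
Z_\lambda(h)=\lambda^{-1}\|\la\lambda x\ra^\sigma h\|_2,\qquad
\|h\|_{r,p}=\big\|\|h\|_p\big\|_{L^r(I_T)},\qquad
\|h\|_\inn=\Big\|\sup_{|x|\leq T/2}|h|_\A\Big\|_{L^2(I_T)},
\]
and the weights $w_\lambda=\lambda^{-\beta}\la\lambda\ra^{-10}$. Let $\ve_1=C_*\ve\ll1$, with $C_*$ large. We assume that for all $\lambda$, all $1\leq T\leq T_*$ and $t\in I_T$,
\begin{equation}\label{boot}
\|V^\sharp(t)\|_{(2m)}\leq\ve_1t,\qquad Z_\lambda(f_\lambda(t))\leq\ve_1w_\lambda,\qquad\|z_\lambda\|_\inn\leq\ve_1\la\lambda\ra w_\lambda\Big(\frac\lambda T\Big)^{1/2}.
\end{equation}
Our aim is to prove the same bounds with $\ve_1$ replaced by $C(\ve+\ve_1^2)$, where $C$ does not depend on $C_*$ or $T_*$.

\subsection{Linear estimates}
\begin{lemma}\label{linear}
Let $\widehat h$ be supported in $\{|\xi|\sim\lambda\}$, let $t\in I_T$, and set $v=e^{-itH}h$. Then
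\begin{align}
\|v\|_4&\lesssim(\lambda/T)^{1/2}Z_\lambda(h),\label{L4}\\
|v|_\A(x)&\lesssim(\lambda/T)^{1/2}\|h\|_2&&\text{for }|x|\geq T/2,\label{Lout1}\\
|v|_\A(x)&\lesssim T^{-1}\la\lambda\ra^{1/2}Z_\lambda(h)+T^{-3/2}\lambda^{-1/2}\|\la\Omega\ra^4h\|_2&&\text{for }|x|\geq T/2,\label{Lout2}\\
\|v\|_\inn&\lesssim\lambda^{1/2}\log(2+\lambda T)\|h\|_2,\label{Lin1}\\
\|v\|_\inn&\lesssim\lambda T^{-1/2}Z_\lambda(h).\label{Lin2}
\end{align}
\end{lemma}

\begin{proof}
Interpolating \eqref{disp} with the $L^2$ bound gives $\|v\|_4\lesssim T^{-1/2}\|h\|_{4/3}$. Since $\sigma>1/2$, H\"older's inequality gives $\|h\|_{4/3}\lesssim\lambda^{1/2}Z_\lambda(h)$. This is \eqref{L4}. The function $F=|v|_\A$ is radial, so $|x|F(x)^2\lesssim\|F\|_{L^2}\|\n F\|_{L^2}\lesssim\lambda\|h\|_2^2$. This is \eqref{Lout1}.

For \eqref{Lout2} we write $v^\sharp(x,\cdot)$ as a Fourier integral in polar coordinates, and apply the stationary phase formula on the circle (\cite{Hor}, theorem 7.7.5). The main terms are constant multiples of
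\[
|x|^{-1/2}\int e^{\pm ir|x|-itH(r)}\,r^{1/2}\chi(r/\lambda)A_\pm(r)\,dr,\qquad A_\pm(r)=\widehat{h^\sharp}(\pm rx/|x|,\cdot)\in\A,
\]
where $\chi$ is a cut-off to $r\sim1$. The remainder is bounded by
\[
\sum_{j\leq4}\int(r|x|)^{-3/2}|\Omega^j\widehat h|_\A(r)\,r\,dr\lesssim T^{-3/2}\lambda^{-1/2}\|\la\Omega\ra^4h\|_2.
\]
Interpolation between the exponents $0$ and $1$ shows that $\|A_\pm(\lambda\,\cdot)\|_{H^\sigma(\R,\A)}\lesssim Z_\lambda(h)$. Since $\sigma>1/2$, we can write $A_\pm(r)=\int e^{iry}B_\pm(y)dy$ with $\int\|B_\pm\|_\A\,dy\lesssim Z_\lambda(h)$. For each $y$, van der Corput's lemma bounds the integral in $r$ by $\lambda^{1/2}(tH''(\lambda))^{-1/2}\lesssim T^{-1/2}\la\lambda\ra^{1/2}$. This proves \eqref{Lout2}.

For $R\geq1/\lambda$, the one dimensional Sobolev inequality gives
\[
\sup_{R\leq|x|\leq2R}F^2\lesssim\frac1R\int_{|x|\leq2R}\big(\lambda F^2+\lambda^{-1}|\n F|^2\big)dx.
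\]
By \eqref{smoothing}, the time integral of the right hand side is $\lesssim\lambda\|h\|_2^2$. On the disc $|x|\leq1/\lambda$ the same bound follows from \eqref{smoothing} and the embedding $H^2\subset L^\infty$ at scale $1/\lambda$. Summing over dyadic $R$ gives \eqref{Lin1}.

Finally, write $h=\widetilde P_\lambda(1_{|y|\leq T/4}h)+\widetilde P_\lambda(1_{|y|>T/4}h)$, where $\widetilde P_\lambda$ is a slightly larger projector. Since $H'\geq1$, two integrations by parts show that the kernel of $e^{-itH}\widetilde P_\lambda$ is $O(\lambda^2(\lambda T)^{-2})$ on $\{|x|\leq3t/4\}$. As $\|1_{|y|\leq T/4}h\|_1\lesssim T\lambda Z_\lambda(h)$, the first part contributes $O(\lambda T^{-1}Z_\lambda(h))$ pointwise on $\{|x|\leq T/2\}$. By \eqref{Lin1}, the second part contributes at most
\[
\lambda^{1/2}\log(2+\lambda T)\la\lambda T\ra^{-\sigma}\lambda Z_\lambda(h)\lesssim\lambda T^{-1/2}Z_\lambda(h)
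\]
to $\|v\|_\inn$. This proves \eqref{Lin2}.
\end{proof}

\subsection{The decay and the energy bound}
Set $L=T^{\gamma+\delta}$, and let $\Pi$ be the projector on the angular modes $|k|>L$. The first bound in \eqref{boot} gives $\|\p_\theta^j\p_x^\alpha V^\sharp\|_{L^2}\lesssim\ve_1T^{1+j\gamma}$ for $2j+|\alpha|\leq2m$. Since $m\geq10^3/\delta$, it follows that on $I_T$
\begin{equation}\label{negl}
\|\la\Omega\ra^{10}\Pi z\|_{H^{10}}\lesssim\ve_1T^{-300},\qquad\|\la\Omega\ra^{10}z_\lambda\|_{L^2}\lesssim\ve_1(\lambda T)^{-300}\quad\text{for }\lambda>T^\delta.
\end{equation}
The same bounds hold for $f$ and $V^\sharp$. In particular, for $j\leq4$,
\begin{equation}\label{cost}
|\Omega^jz_\lambda|_\A\leq L^j|z_\lambda|_\A+|\Omega^j\Pi z_\lambda|_\A,
\end{equation}
where the last term is $O(\ve_1T^{-300})$ in $L^2\cap L^\infty$. So for $T^{-1}\leq\lambda\leq T^\delta$, all the bounds on $z_\lambda$ in \eqref{boot} and in \eqref{dec1}, \eqref{dec2} below hold for $\Omega^jz_\lambda$ with an extra factor $L^j$.

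\begin{prop}\label{decay}
For $t\in I_T$ we have
\begin{equation}\label{dec1}
\|z_\lambda\|_2\lesssim\ve_1\lambda w_\lambda,\qquad\|z_\lambda\|_4\lesssim\ve_1(\lambda/T)^{1/2}w_\lambda,\qquad\|z_\lambda\|_\infty\lesssim\ve_1\lambda T^{-1/2}w_\lambda,
\end{equation}
\begin{equation}\label{dec2}
\|z_\lambda\|_{2,\infty}\lesssim\ve_1T^{-1/2}\la\lambda\ra^2w_\lambda\min\big(1,\lambda^{1/2}+(\lambda^3T)^{1/2}\big).
\end{equation}
Consequently
\begin{equation}\label{dec3}
\sum_\lambda\la\lambda\ra^3\|z_\lambda\|_{2,\infty}\lesssim\ve_1T^{\gamma-1/2},\qquad\sum_\lambda\lambda\la\lambda\ra^3\|z_\lambda\|_{2,\infty}\lesssim\ve_1T^{-1/2},
\end{equation}
\begin{equation}\label{decN}
\|\N_\lambda\|_{1,2}\lesssim\ve_1^2\lambda\la\lambda\ra T^\gamma,\qquad\|\N_\lambda\|_{2,4}\lesssim\ve_1^2\lambda\la\lambda\ra T^{\gamma-1}.
\end{equation}
\end{prop}

\begin{proof}
The bounds \eqref{dec1} follow from \eqref{boot}, \eqref{L4} and Bernstein's inequality. For $\lambda>T^\delta$, \eqref{dec2} follows from \eqref{negl}. For $\lambda\leq T^\delta$, the region $|x|\leq T/2$ is controlled by \eqref{boot}. In the region $|x|\geq T/2$ we use \eqref{Lout1} if $\lambda^3T\leq1$. Otherwise we use \eqref{Lout2}, whose last term is $\lesssim\ve_1T^{-3/2}L^4\lambda^{1/2}w_\lambda$, with $L^4\leq T^{1/2}$.

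We get \eqref{dec3} by summation, since $\gamma=\beta/3$. By \eqref{dec1}, $\|V\|_2+\|V\|_\infty+\|\n V\|_\infty\lesssim\ve_1$ and $\|V\|_4\lesssim\ve_1T^{-1/2}$. Since $\A$ is an algebra,
\begin{equation}\label{pointN}
|nu|_\A+|\mathcal P|_\A\lesssim|V|_\A\big(|V|_\A+|\n V|_\A\big).
\end{equation}
We bound the last factor by \eqref{dec3} and obtain \eqref{decN}.
\end{proof}

By \eqref{dec3} and the Cauchy-Schwarz inequality, the integral in proposition \ref{energy} is $O(\ve_1)$ on each $I_T$. Hence
\begin{equation}\label{energyfinal}
\|V^\sharp(t)\|_{(2m)}\lesssim\ve\,t^{C\ve_1}\leq\ve t.
\end{equation}
This improves the first bound in \eqref{boot}. It also shows that \eqref{negl} holds with $\ve$ in place of $\ve_1$.

\subsection{Bounds for the weighted norm at large distances}
From now on $R=T^{1+2\delta}$.

\begin{prop}\label{far}
Let $t\in I_T$, and let $h=V(t)$, or $h=f_\lambda(t)$ with $T^{-1}\leq\lambda\leq T^\delta$. Then
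\begin{equation}\label{far1}
\|xh\|_{L^2(|x|\geq R)}\lesssim\ve,\qquad\|xh\|_{L^2}\lesssim\ve R,\qquad\big\||x|^\sigma1_{|x|\geq R}h\big\|_2\lp\ve T^{2\gamma-1/2}.
\end{equation}
Moreover, for these values of $\lambda$,
\begin{equation}\label{far2}
\|xf_\lambda(t)\|_{L^2}\lp\ve_1w_\lambda(\lambda T)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\kappa=R^{1/m-1}\leq T^{-1-\delta}$ and $\vartheta=1+\min(\kappa|x|,|x|^{1/m})$. Then $|\n\vartheta|\leq\kappa$, $\vartheta^m\lesssim\la x\ra$, and $\vartheta^m\geq|x|$ for $|x|\geq R$. Proposition \ref{flux} and \eqref{energyfinal} give $\|\vartheta^mV\|_{L^2}\lesssim\ve$, because $\kappa T^{1+1/m}\leq1$.

We have $f_\lambda=M(D)V$, with $|\p^\alpha M|\lesssim\kappa^{-|\alpha|}$ for all $\alpha$. By Leibniz's rule, $M(D)$ is bounded on $L^2(\la\kappa(x-x_0)\ra^{2k}dx)$ for every $k$, uniformly in $x_0$. So for two squares $Q,Q'$ of side $1/\kappa$, the operator $1_QM(D)1_{Q'}$ has norm $O(\la\kappa\operatorname{dist}(Q,Q')\ra^{-k})$ on $L^2$. Since $\vartheta(x)\lesssim\vartheta(y)\la\kappa(x-y)\ra$, Schur's test gives $\|\vartheta^mf_\lambda\|_{L^2}\lesssim\ve$. The first two bounds in \eqref{far1} follow.

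For the third one, $(1-\Pi)h$ contributes $O(L^2R^{\sigma-1}\ve)$. The part $\Pi h$ contributes $O(\ve T^{-100})$, by \eqref{interp} and \eqref{negl}. To get \eqref{far2}, we bound the region $|x|\leq R$ by $(\lambda R)^{1-\sigma}Z_\lambda(f_\lambda)$, and use \eqref{far1} in the other region.
\end{proof}

\begin{lemma}\label{start}
If $t=1$, or if $t\in I_T$ and $\lambda>T^\delta$, then $Z_\lambda(f_\lambda(t))\lesssim\ve w_\lambda$. If $\lambda>T^\delta$, we also have $\|z_\lambda\|_\inn\lesssim\ve w_\lambda(\lambda/T)^{1/2}$.
\end{lemma}

\begin{proof}
For $\lambda>T^\delta$ we have $\|xf_\lambda\|_{L^2}\lesssim\ve(R+\lambda T)$. Both bounds then follow from \eqref{negl}, using \eqref{interp} for the first and Bernstein's inequality for the second.

It remains to treat $t=1$ and $\lambda\leq1$. Then $f_\lambda=k_\lambda*V_0$, with $|k_\lambda|\lesssim\lambda^2\la\lambda x\ra^{-10}$. By \eqref{interp}, $\|\la x\ra^{1-\beta}V_0\|_2\lesssim\ve$. Hence
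\[
\|1_{|x|\leq1/\lambda}V_0\|_1\lesssim\ve\lambda^{-\beta},\qquad\|\la\lambda x\ra^\sigma1_{|x|>1/\lambda}V_0\|_2\lesssim\ve\lambda^{1-\beta},
\]
and Young's inequality concludes.
\end{proof}

\section{Bounds for the nonlinear terms, end of proof}\label{secquad}
The main estimate concerns the increment $f_\lambda(t)-f_\lambda(T)=\int_T^te^{isH}\N_\lambda\,ds$.

\begin{prop}\label{increment}
For $\lambda\leq T^\delta$ we have
\begin{align*}
\sup_{t\in I_T}Z_\lambda\big(f_\lambda(t)-f_\lambda(T)\big)&\lp(\ve+\ve_1^2)\,w_\lambda T^{-\gamma},\\
\big\|e^{-itH}\big(f_\lambda(t)-f_\lambda(T)\big)\big\|_\inn&\lp\ve_1^2\,w_\lambda(\lambda/T)^{1/2}T^{-\gamma}.
\end{align*}
\end{prop}

The proof occupies sections \ref{secred} to \ref{secdirect}. We write $\lambda_0$ for the output frequency $\lambda$, and $w_i=w_{\lambda_i}$. We will often use the following consequence of \eqref{Lin1} and Minkowski's inequality: if $F$ has frequency $\lambda_0\leq T^\delta$, then
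\begin{equation}\label{duhamelin}
\bigg\|\int_T^te^{-i(t-s)H}F(s)\,ds\bigg\|_\inn\lp\lambda_0^{1/2}\|F\|_{1,2}.
\end{equation}

\subsection{First reductions, cubic and higher order terms}\label{secred}
\paragraph{Very low frequencies}
Let $\lambda_0<1/T$. Then $e^{isH}P_{\lambda_0}$, $s\leq2T$, is bounded for the weight $\la\lambda_0x\ra^\sigma$. By \eqref{far1}, $\|\la\lambda_0x\ra^\sigma V\|_2\lp\ve_1$. From \eqref{pointN} and \eqref{dec3}, the $Z_{\lambda_0}$ norm of the increment is $\lp\ve_1^2T^\gamma\lesssim\ve_1^2w_0T^{\gamma-\beta}$. By \eqref{duhamelin} and \eqref{decN}, the second norm in the proposition is $\lp\ve_1^2\lambda_0^{3/2}T^\gamma$. Both bounds are sufficient. From now on $T^{-1}\leq\lambda_0\leq T^\delta$.

\paragraph{Large distances}
By \eqref{far1}, the region $|x|\geq R$ contributes to the $Z_{\lambda_0}$ norm of the increment at most
\[
\lambda_0^{\sigma-1}\ve T^{2\gamma-1/2}\lp\ve T^{2\gamma}(\lambda_0T)^{-\beta}\lp\ve w_0T^{-\gamma}.
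\]
It is therefore enough to bound $Z'(J)=\lambda_0^{-1}\|\la\lambda_0x\ra^\sigma1_{|x|\leq R}J\|_2$. Set
\[
E=\ve_1^2w_0(\lambda_0/T)^{1/2}.
\]
We say that a function $J(t)$ is \emph{acceptable} if
\[
(\lambda_0/T)^{1/2}\sup_{I_T}Z'(J)+\|e^{-itH}J\|_\inn\lp ET^{-\gamma}.
\]
We must show that the increment is acceptable. Note that $(\lambda_0/T)^{1/2}Z'(J)\lp\|J\|_2$. Together with \eqref{Lin1} and \eqref{duhamelin}, this gives a criterion. If $F$ and $G$ have frequency $\lambda_0$, then
\begin{equation}\label{criterion}
\begin{gathered}
J(t)=\int_T^te^{isH}F\,ds+\big[e^{isH}G(s)\big]_T^t\quad\text{is acceptable as soon as}\\
\|F\|_{1,2}+\|G\|_{\infty,2}+\|G\|_{2,\infty}\lp ET^{-\gamma}.
\end{gathered}
\end{equation}

\paragraph{Cubic terms and extreme input frequencies}
The part of $\mathcal P$ of order at least $3$ is $O(|V|_\A^2(|V|_\A+|\n V|_\A))$ in $\A$. By \eqref{dec3}, it contributes $O(\ve_1^3\lambda_0T^{2\gamma-1})$ to $\|\N_{\lambda_0}\|_{1,2}$.

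Let $z^+=z$ and $z^-=\overline z$. The quadratic part of $\N$ is a finite sum of terms $q_0(D)(q_1(D)z^\pm\,q_2(D)z^\pm)$. On $\{|\xi|\sim\lambda\}$, the symbol $q_0$ has size $\lambda\la\lambda\ra$, and $q_1,q_2$ have size at most $\la\lambda\ra$. Inputs with frequency larger than $T^\delta$ contribute $O(\ve_1^2T^{-100})$, by \eqref{negl}. Inputs with frequency smaller than $1/T$ have total norm $O(\ve_1T^{\beta-1})$ in $\|\cdot\|_2$. By \eqref{dec3} they contribute $\lp\ve_1^2\lambda_0T^{\beta+\gamma-1}$.

All these terms are $\lp ET^{-1/4}$ in the norm $\|\cdot\|_{1,2}$, so they are acceptable by \eqref{criterion}.

\subsection{Splitting of the quadratic terms}
Up to exchanging the inputs, we are left with $O(\log^2(2T))$ terms
\[
J(t)=\int_T^te^{isH}B_q(z_1,z_2)\,ds,\qquad z_i=z^{\iota_i}_{\lambda_i},\quad\iota_i=\pm,\quad T^{-1}\leq\lambda_2\leq\lambda_1\leq T^\delta.
\]
Here, with $\xi=\zeta+\eta$,
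\[
\widehat{B_b(h_1,h_2)}(\xi)=\int b(\zeta,\eta)\,\widehat{h_1}(\zeta)\widehat{h_2}(\eta)\,d\eta.
\]
The symbol $q$ is invariant under rotations. It is supported in the region $\{|\xi|\sim\lambda_0,\ |\zeta|\sim\lambda_1,\ |\eta|\sim\lambda_2\}$, and so are all the symbols to which $B$ is applied below. We set
\[
\Phi=H(\xi)-\iota_1H(\zeta)-\iota_2H(\eta),\qquad\Lambda=\lambda_1,\qquad\mu=\min(\lambda_0,\lambda_2).
\]
The region is empty unless $\max(\lambda_0,\lambda_2)\sim\Lambda$, in which case $\lambda_0\lambda_1\lambda_2\sim\mu\Lambda^2$.

Let $p$ be the low frequency variable: $p=\eta$ if $\lambda_2\leq\lambda_0$, and $p=\xi$ otherwise. We use $(p,\zeta)$ as coordinates, and write $b\in S(A)$ if, in the region above,
\[
|\p_p^\alpha\p_\zeta^{\alpha'}b|\lp A\,\mu^{-|\alpha|}\Lambda^{-|\alpha'|}\qquad\text{for }|\alpha|+|\alpha'|\leq20.
\]
Powers of $\la\Lambda\ra$ are absorbed in $\lp$. All our symbols satisfy these bounds for any fixed number of derivatives. We have $q\in S(\lambda_0)$. If $b\in S(A)$ is supported in the region, then
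\begin{equation}\label{kernel}
B_b(h_1,h_2)(x)=\int k(y)\,h_1(x-y_1)h_2(x-y_2)\,dy,\qquad\int|k(y)|(1+\mu|y|)\,dy\lp A,
\end{equation}
by Fourier inversion in $(p,\zeta)$. So $B_b$ obeys H\"older's inequalities with norm $\lp A$, both for the usual norms and for the $\A$-valued ones. The next lemma is proved in the appendix.

\begin{lemma}\label{symbols}
\begin{enumerate}
\item There are rotation invariant symbols $\mathfrak a\in S(\mu^{-1}\Lambda^{-2})$ and $\mathfrak b\in S(\mu^{-1}\Lambda^{-3})$ such that $1=\Phi\,\mathfrak a+(\zeta\wedge\eta)\,\mathfrak b$.
\item If $b\in S(1)$ is supported in the region, there are vector valued symbols $b_{j_1j_2}\in S(\Lambda)$ such that
\[
x\,B_{(\zeta\wedge\eta)b}(h_1,h_2)=\sum_{j_1+j_2\leq1}B_{b_{j_1j_2}}(\Omega^{j_1}h_1,\Omega^{j_2}h_2).
\]
\item Let $\p_r=\frac\xi{|\xi|}\cdot\n_\xi$, taken at fixed $\eta$. Then $\p_r$ maps $S(A)$ to $S(A/\lambda_0)$. Moreover $\p_r\Phi=\Phi\,c_1+c_2$, with rotation invariant symbols $c_1\in S(1/\lambda_0)$ and $c_2\in S(\Lambda^2)$.
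\end{enumerate}
\end{lemma}

Three quantities govern the estimates:
\[
M=\frac{\ve_1^2(\lambda_1\lambda_2)^{1/2}w_1w_2}T,\qquad X=T\lambda_0\lambda_1\lambda_2\sim T\mu\Lambda^2,\qquad Y=\Big(\frac{\lambda_0}{\lambda_1\lambda_2}\Big)^\beta.
\]
Since $w_1w_2\lp w_0Y$ and $Y=(X/T)^\beta(\lambda_1\lambda_2)^{-2\beta}$, we have
\begin{equation}\label{XY}
\lambda_0TM\lp E\,X^{1/2}Y,\qquad Y\leq T^{-\beta}X^\beta\lambda_2^{-4\beta}.
\end{equation}
We distinguish the cases $X\geq\lambda_2^{-1/4}$ and $X<\lambda_2^{-1/4}$. In both of them the outcome depends on the inequality
\begin{equation}\label{expo}
\tfrac18-\tfrac{17}4\beta>0,\qquad\text{which gives}\qquad\lambda_2^{1/8-17\beta/4}\lp1.
\end{equation}

\subsection{Time non resonant terms and null forms}
\begin{lemma}\label{bilinear}
Let $b\in S(1)$ be rotation invariant and supported in the region. Set $G=B_b(z_1,z_2)$ and $F=B_b(\N_1,z_2)+B_b(z_1,\N_2)$, where $\N_i=\N^{\iota_i}_{\lambda_i}$. Then
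\begin{equation}\label{ipp}
ie^{isH}B_{\Phi b}(z_1,z_2)=\p_s\big(e^{isH}G\big)-e^{isH}F,
\end{equation}
\begin{equation}\label{FG}
\|G\|_{\infty,2}+\|G\|_{2,\infty}\lp M,\qquad\|F\|_{1,2}\lp T^\gamma M,
\end{equation}
\begin{equation}\label{null}
\|B_{(\zeta\wedge\eta)b}(z_1,z_2)\|_{1,2}\lp\Lambda T^\gamma M.
\end{equation}
\end{lemma}

\begin{proof}
The identity \eqref{ipp} follows from \eqref{eqz}. By proposition \ref{decay},
\[
\|G\|_2\lp\|z_1\|_4\|z_2\|_4\lesssim M,\qquad\|G\|_{2,\infty}\lp\|z_1\|_{2,\infty}\|z_2\|_{\infty,\infty}\lp\frac{\ve_1^2\lambda_2w_1w_2}T\leq M.
\]
Next, since $\lambda_2\lp\lambda_2^{1/2}w_2$,
\[
\|B_b(z_1,\N_2)\|_{1,2}\lp\|z_1\|_{2,4}\|\N_2\|_{2,4}\lp\ve_1^3\lambda_1^{1/2}w_1\,\lambda_2T^{\gamma-1}\lp T^\gamma M.
\]
The other term of $F$ is bounded in the same way.

We turn to \eqref{null}. We have $(\zeta\wedge\eta)b\in S(\mu\Lambda)$. We combine this with lemma \ref{symbols}(2) and \eqref{kernel}, applied to the lifts. This gives
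\[
|B_{(\zeta\wedge\eta)b}(z_1,z_2)|_\A(x)\lp\frac\Lambda{|x|+\mu^{-1}}\sum_{j_1+j_2\leq1}\int k(y)\,|\Omega^{j_1}z_1|_\A(x-y_1)\,|\Omega^{j_2}z_2|_\A(x-y_2)\,dy,
\]
with $k\geq0$ and $\int k(y)(1+\mu|y|)dy\leq1$. By \eqref{cost}, the rotation costs a factor $L\lp T^\gamma$.

If $|x|\geq T/4$ or $|y|\geq T/4$, then $(|x|+\mu^{-1})^{-1}\lesssim T^{-1}(1+\mu|y|)$. We use the $L^4$ bound on both factors. This part is $\lp\Lambda T^{-1}\cdot T\cdot LM$ in the norm $\|\cdot\|_{1,2}$.

If $|x|,|y|\leq T/4$, then $|x-y_i|\leq T/2$. The function $(|x|+\mu^{-1})^{-1}$ has norm $\lp1$ in $L^2(|x|\leq T)$. So by the third bound in \eqref{boot}, this part is at most
\[
\lp\Lambda\sum_{j_1+j_2\leq1}\|\Omega^{j_1}z_1\|_\inn\|\Omega^{j_2}z_2\|_\inn\lp\Lambda LM.\qedhere
\]
\end{proof}

\paragraph{The case $X\geq\lambda_2^{-1/4}$}
We write $q=\Phi\,(q\mathfrak a)+(\zeta\wedge\eta)(q\mathfrak b)$, with $q\mathfrak a\in S(\lambda_0T/X)$ and $q\mathfrak b\in S(\lambda_0T/(X\Lambda))$. By lemma \ref{bilinear}, $J$ has the form \eqref{criterion}. Using \eqref{XY} and \eqref{expo}, the sum of the three norms is at most
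\[
\lp\frac{\lambda_0T}X\,T^\gamma M\lp E\,T^\gamma YX^{-1/2}\leq E\,T^{\gamma-\beta}X^{\beta-1/2}\lambda_2^{-4\beta}\leq E\,T^{-2\gamma}\lambda_2^{1/8-17\beta/4}\lp E\,T^{-2\gamma}.
\]
Hence $J$ is acceptable.

\subsection{The nearly resonant terms}\label{secdirect}
We now assume $X<\lambda_2^{-1/4}$. Then $1+X\lp\lambda_2^{-1/4}$, and \eqref{XY}, \eqref{expo} give
\begin{equation}\label{gain}
Y(1+X)^{1/2}\lambda_2^{1/4}\lp T^{-\beta}\lambda_2^{1/8-17\beta/4}\lp T^{-\beta}.
\end{equation}

\paragraph{The direct estimate}
Let $M'=\lambda_0TM$. We put $z_1$ in $L^\infty$ and $z_2$ in $L^2$:
\begin{equation}\label{direct}
\|B_q(z_1,z_2)\|_{1,2}\lp\lambda_0T^{1/2}\|z_1\|_{2,\infty}\|z_2\|_{\infty,2}\lp\ve_1^2\lambda_0\lambda_2w_1w_2=(\lambda_2/\Lambda)^{1/2}M'.
\end{equation}
By \eqref{duhamelin}, \eqref{XY} and \eqref{gain},
\[
\|e^{-itH}J\|_\inn\lp(\lambda_0\lambda_2/\Lambda)^{1/2}M'\lp E\,X^{1/2}Y\lambda_2^{1/2}\lp E\,T^{-\beta}.
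\]
It remains to bound $Z'(J)\leq Z_{\lambda_0}(J)$. From \eqref{direct}, Leibniz's rule and \eqref{cost},
\begin{equation}\label{Jrot}
\|J\|_2\lp(\lambda_2/\Lambda)^{1/2}M',\qquad\|\la\Omega\ra^5J\|_{L^2}\lp L^3(\lambda_2/\Lambda)^{1/2}M'.
\end{equation}

\paragraph{The weighted estimate}
The bound $|x|\leq R$ is too crude here, and we estimate $xJ$. We claim that
\begin{equation}\label{xJ}
\|xJ\|_{L^2}\lp TM'\,\Gamma,\qquad\Gamma=\Lambda^2+\frac{T^\gamma}{T\lambda_0}+\frac1{(T\lambda_2)^{1/2}}.
\end{equation}
The angular part of $\n\widehat J$ has norm $\lesssim\lambda_0^{-1}\|J\|_2\lp M'/\lambda_0$, which is at most $TM'\Gamma$. For the radial part we write, with $f_i=f^{\iota_i}_{\lambda_i}$,
\[
\widehat J(\xi)=\int_T^t\!\!\int e^{is\Phi}\,q\,\widehat{f_1}(s,\xi-\eta)\widehat{f_2}(s,\eta)\,d\eta\,ds.
\]
We apply $\p_r$ and use lemma \ref{symbols}(3). There are four terms.
\begin{itemize}
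\item If $\p_r$ hits $q$, the symbol is in $S(1)$. By \eqref{FG} this term is $\lp TM=M'/\lambda_0$.
\item If $\p_r$ hits $\widehat{f_1}$, we use \eqref{far2} and \eqref{dec2}. This term is
\[
\lp\lambda_0\sup_{I_T}\|xf_1\|_{L^2}\,\|z_2\|_{1,\infty}\lp\ve_1^2\lambda_0w_1w_2(\lambda_1T)^{1/2}=TM'(T\lambda_2)^{-1/2}.
\]
\item The derivative of the phase produces the symbol $is\,c_2q$, with $c_2q\in S(\lambda_0\Lambda^2)$. By \eqref{FG} this term is $\lp T^2\lambda_0\Lambda^2M=TM'\Lambda^2$.
\item It also produces $is\,\Phi\,c_1q$, with $c_1q\in S(1)$. We multiply \eqref{ipp} by $s$ and integrate by parts. By \eqref{FG} this term is $\lp T^{1+\gamma}M=T^\gamma M'/\lambda_0$.
\end{itemize}
This proves \eqref{xJ}.

We now apply \eqref{interp} with $s=\sigma$ and $j=2$, noting that $2/(1-\sigma)\leq5$. The ratio of the bounds in \eqref{xJ} and \eqref{Jrot} lies between two fixed powers of $T$, so $\sigma$ can be replaced by $1/2$ at the cost of $T^{C\delta}$. We get
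\[
Z_{\lambda_0}(J)\lp\lambda_0^{-1/2}\big(TM'\Gamma\big)^{1/2}\big(L^3(\lambda_2/\Lambda)^{1/2}M'\big)^{1/2}.
\]
The unweighted term $\lambda_0^{-1}\|J\|_2$ also obeys this bound, because $T\Gamma\geq1/\lambda_0$. By \eqref{XY},
\[
(\lambda_0/T)^{1/2}Z_{\lambda_0}(J)\lp E\,L^{3/2}\,Y(X\Gamma)^{1/2}(\lambda_2/\Lambda)^{1/4}.
\]
Both $T\lambda_0$ and $T\lambda_2$ are at least $T\mu\sim X/\Lambda^2$. Therefore
\[
X\Gamma\lesssim\Lambda^2X+T^\gamma\Lambda^2+\Lambda X^{1/2}\lp T^\gamma\Lambda(1+X).
\]
With \eqref{gain} we conclude that
\[
(\lambda_0/T)^{1/2}Z_{\lambda_0}(J)\lp E\,T^{2\gamma}\,Y(1+X)^{1/2}\lambda_2^{1/4}\lp E\,T^{2\gamma-\beta}=E\,T^{-\gamma}.
\]
So $J$ is acceptable, and proposition \ref{increment} is proved.\qed

\subsection{Existence and uniqueness}\label{secend}
We fix $\delta$ so small that the factor $T^{C\delta}$ in proposition \ref{increment} is at most $T^{\gamma/2}$.

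Given $\lambda$, lemma \ref{start} bounds $Z_\lambda(f_\lambda(t))$ up to the first dyadic time $T\geq1$ such that $T^\delta\geq\lambda$. After that time we sum the increments, and obtain
\[
Z_\lambda(f_\lambda(t))\lesssim(\ve+\ve_1^2)w_\lambda.
\]
For $\lambda\leq T^\delta$ we write $z_\lambda(t)=e^{-itH}f_\lambda(T)+e^{-itH}(f_\lambda(t)-f_\lambda(T))$. We use \eqref{Lin2} for the first term and proposition \ref{increment} for the second. For $\lambda>T^\delta$ we use lemma \ref{start}. In both cases
\[
\|z_\lambda\|_\inn\lesssim(\ve+\ve_1^2)\la\lambda\ra w_\lambda(\lambda/T)^{1/2}.
\]
Together with \eqref{energyfinal}, this shows that \eqref{boot} holds with $\ve_1/2$, provided $C_*$ is large and then $\ve_0$ is small.

Assume first that $V_0\in C_c^\infty$. As long as $\|V\|_{W^{1,\infty}}$ is small, the solution lies in every $H^s$ by the blow-up criterion. It decays rapidly by proposition \ref{flux}, so it is in the Schwartz class. On a bounded time interval, the ratios of the two sides in the last two bounds of \eqref{boot} tend to $0$ uniformly as $\lambda\to0$ or $\infty$. The best constant in \eqref{boot} is therefore continuous in $T_*$. For $T_*=1$ it is $O(\ve)$, by lemma \ref{start}. By continuity, \eqref{boot} holds as long as the solution exists, and the blow-up criterion shows that the solution is global. The bounds of theorem \ref{main} follow from \eqref{dec1}, \eqref{dec3} and \eqref{energyfinal}. Moreover proposition \ref{increment} and \eqref{negl} give
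\begin{equation}\label{cauchy}
\sup_{T\leq t\leq2T}\|f(t)-f(T)\|_{L^2}\lesssim\ve T^{-\gamma/2}.
\end{equation}

Now let $V_0$ satisfy \eqref{data}, with $u_0=\n\phi_0$. Let $\chi\in C_c^\infty(|x|<2)$ be radial and equal to $1$ for $|x|\leq1$. Let $c_N$ be the mean of $\phi_0$ on $\{N\leq|x|\leq2N\}$. We replace $(n_0,\phi_0)$ by $\chi(x/N)(n_0,\phi_0-c_N)$, and then apply a radial mollifier. By Poincar\'e's inequality and the formula $\Omega\phi_0=x\wedge u_0$, the new data have size $O(\ve)$ in the norm \eqref{data}. They converge to $V_0$ in $H^{2m}$.

The corresponding solutions satisfy the bounds above uniformly. By compactness a subsequence converges, locally in space and time, to a global solution. This limit satisfies the same bounds, including \eqref{cauchy}, by lower semicontinuity. By uniqueness and the blow-up criterion, it is the solution given by theorem \ref{local}.

\subsection{Scattering}
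We interpolate between \eqref{cauchy} and the bound $\|f(t)\|_{H^{2m}}\lesssim\ve t^{C\ve}$. For $\ve_0$ small enough this gives
\[
\sup_{T\leq t\leq2T}\|f(t)-f(T)\|_{H^{2m-1}}\lesssim\ve T^{-c},\qquad c=\frac\gamma{8m}.
\]
So $f(t)$ converges in $H^{2m-1}$ to some $f_+$, at the rate $\ve t^{-c}$. We take for $V_+$ the linear solution associated with $e^{-itH}f_+$. This ends the proof of theorem \ref{main}.

For corollary \ref{coroGP}, we apply the theorem with $K=1/\rho$ and $g=2(\rho-1)$. We define $\phi$ from $\phi_0$ by integrating $\p_t\phi=-\frac12|u|^2-g+K\Delta\rho+\frac12K'|\n\rho|^2$. Then $\n\phi=u$, and $\sqrt\rho\,e^{i\phi/2}$ is a finite energy solution of \eqref{GP}. Such a solution is unique \cite{Gerard}.

\appendix
\section{The multiplier estimates}
We prove lemma \ref{symbols}. The product of elements of $S(A)$ and $S(A')$ is in $S(AA')$. A function of only one of the variables $\xi,\zeta,\eta$, which is a symbol of size $A$ at the scale of this variable, belongs to $S(A)$. Note also that $\zeta\wedge\eta=\zeta\wedge p\in S(\mu\Lambda)$.

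\subsection{The decomposition of the constant symbol}
We first check \eqref{magic}. Let $s_0,s_1,s_2$ denote $|\xi|^2,|\zeta|^2,|\eta|^2$, and let $e_1=e,e_2,e_3$ be their elementary symmetric functions. By Heron's formula, $e_1^2-4e_2=-4(\zeta\wedge\eta)^2$. With $h_i=s_i+s_i^2$, the left hand side of \eqref{magic} equals $(\sum h_i)^2-4\sum_{i<j}h_ih_j$. We have
\[
\sum h_i=e_1+e_1^2-2e_2,\qquad\sum_{i<j}h_ih_j=e_2+e_1e_2-3e_3+e_2^2-2e_1e_3.
\]
Expanding, we find $(e_1^2-4e_2)(1+e_1)^2+4e_3(3+2e_1)$, which is \eqref{magic}.

Let $\widetilde\Phi$ be the product of the three phases other than $\Phi$. Then \eqref{magic} reads $1=\Phi\,\mathfrak a+(\zeta\wedge\eta)\,\mathfrak b$, with
\[
\mathfrak a=\frac{\widetilde\Phi}{4(3+2e)e_3},\qquad\mathfrak b=\frac{(1+e)^2\,\zeta\wedge\eta}{(3+2e)e_3}.
\]
Since $1/e_3\in S(\mu^{-2}\Lambda^{-4})$, we get $\mathfrak b\in S(\mu^{-1}\Lambda^{-3})$.

All four phases are in $S(\Lambda)$. Up to sign, the two frequencies other than $p$ are $\zeta$ and $\zeta\pm p$. In two of the phases they appear with opposite signs, and these two phases are in $S(\mu)$. This is clear if $\mu\sim\Lambda$. If $\mu\ll\Lambda$, it follows from
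\[
H(\zeta\pm p)-H(\zeta)=\pm\int_0^1p\cdot\n H(\zeta\pm\tau p)\,d\tau.
\]
Thus $\widetilde\Phi\in S(\mu\Lambda^2)$, and $\mathfrak a\in S(\mu^{-1}\Lambda^{-2})$.

\subsection{The null form}
Up to a constant, $B_{(\zeta\wedge\eta)b}(h_1,h_2)(x)=\iint e^{ix\cdot\xi}(\zeta\wedge\eta)\,b\,\widehat{h_1}(\zeta)\widehat{h_2}(\eta)\,d\zeta d\eta$. Let $\Omega_\zeta,\Omega_\eta$ be the rotation fields in the coordinates $(\zeta,\eta)$. In the plane, $(\zeta\wedge\eta)\,x=(x\wedge\eta)\,\xi-(x\wedge\xi)\,\eta$. Hence
\[
(\zeta\wedge\eta)\,x\,e^{ix\cdot\xi}=i\xi\,\Omega_\eta e^{ix\cdot\xi}-i\eta\,(\Omega_\zeta+\Omega_\eta)e^{ix\cdot\xi}.
\]
We integrate by parts, and use that $\Omega$ commutes with the Fourier transform. The symbols that appear are $\xi b$, $\eta b$, $\Omega_\eta(\xi b)$ and $(\Omega_\zeta+\Omega_\eta)(\eta b)$. The first two are in $S(\Lambda)$.

In the coordinates $(p,\zeta)$ we have $\Omega_\zeta+\Omega_\eta=p^\perp\cdot\p_p+\zeta^\perp\cdot\p_\zeta$, which preserves each class. We also have $\Omega_\eta=\eta^\perp\cdot\p_p$, so $\Omega_\eta(\xi b)\in S(\lambda_0\lambda_2/\mu)$. Since $\lambda_0\lambda_2/\mu=\max(\lambda_0,\lambda_2)\sim\Lambda$, all four symbols are in $S(\Lambda)$.

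\subsection{The radial derivative of the phase}
At fixed $\eta$, the gradient $\n_\xi$ equals $\p_\zeta$ if $p=\eta$, and then $\lambda_0\sim\Lambda$. It equals $\p_p+\p_\zeta$ if $p=\xi$, and then $\lambda_0=\mu$. In both cases $\p_r$ maps $S(A)$ to $S(A/\lambda_0)$.

Let $c=\xi\cdot\zeta/(|\xi||\zeta|)$. Since $H'(r)-1$ is a symbol of size at most $r^2$,
\[
\p_r\Phi=H'(|\xi|)-\iota_1H'(|\zeta|)\,c=1-\iota_1c\quad\text{modulo }S(\Lambda^2).
\]
Let $\Phi'=H(\xi)-\iota_1H(\zeta)+\iota_2H(\eta)\in S(\Lambda)$. Then
\[
\Phi\Phi'=\big(H(\xi)-\iota_1H(\zeta)\big)^2-H(\eta)^2=2|\xi||\zeta|\big(c-\iota_1\la\xi\ra\la\zeta\ra\big)+|\xi|^4+(|\zeta|^2+|\eta|^2)\,\xi\cdot(\zeta-\eta).
\]
The last two terms are in $S(\lambda_0\Lambda^3)$, and $\la\xi\ra\la\zeta\ra-1\in S(\Lambda^2)$. Dividing by $2|\xi||\zeta|$, we obtain $1-\iota_1c=\Phi\,c_1$ modulo $S(\Lambda^2)$, with
\[
c_1=-\frac{\iota_1\Phi'}{2|\xi||\zeta|}\in S(1/\lambda_0).
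\]
This ends the proof of lemma \ref{symbols}.\qed

\end{document}
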